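# Global regularity and relaxation for the De Gregorio equation on the circle with two sign changes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the De Gregorio equation on the circle is globally well posed for every $H^2$ datum with at most two sign changes. There is no assumption of symmetry, smallness, nondegeneracy or zero mean, and the $H^1$ norm grows at most polynomially. We also prove that odd data of any size with exactly two zeros, both simple, relax exponentially to a ground state. The same holds on an open set of mean-zero data containing all of them. The proofs use no computer assistance.

## 1. Introduction

On $\mathbb T=\mathbb R/2\pi\mathbb Z$ consider the De Gregorio model [DG] of the three-dimensional Euler equations,

$$\omega_t+u\omega_x=u_x\omega,\qquad u_x=H\omega,\qquad \int_{\mathbb T}u=0. \tag{1.1}$$

Here $\omega$ is real and $H$ has symbol $-i\operatorname{sgn}k$. There are two main conjectures.

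* **Regularity** [OSW, EJ]: smooth periodic solutions are global.
* **Relaxation** [JSS]: generic smooth mean-zero solutions converge to a ground state $a\sin(x-x_0)$.

Pascual-Caballo [P] proved that all excited states $\sin nx$, $n\ge2$, are unstable, following Guo and Jiu [GJ] for $n=2$. This supports the second conjecture. The best previous results on the conjectures themselves are the following.

* Jia, Stewart and Šverák [JSS] proved both for small perturbations of a ground state. Lei, Liu and Ren [LLR] gave another proof.
* Lei, Liu and Ren [LLR] proved regularity for data of one sign.
* Chen [C] proved regularity for odd data of one sign on $(0,\pi)$, under a weighted derivative condition. Hou, Qin and Song [HQS] treat the same symmetry class under a different side condition.

To our knowledge, every regularity result for general large sign-changing data has required odd symmetry. Relaxation was not known away from the ground states, even for odd data.

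We say that $\omega_0$ has *at most two sign changes* if it has one sign, or if there are $e_0<c_0<e_0+2\pi$ such that

$$\omega_0\le0\ \text{ on }[e_0,c_0],\qquad \omega_0\ge0\ \text{ on }[c_0,e_0+2\pi]. \tag{1.2}$$

The zero set is otherwise arbitrary.

**Theorem 1.** *Let $\omega_0\in H^2(\mathbb T)$ have at most two sign changes. Then the solution of (1.1) exists for all $t\in\mathbb R$, and*
$$\|\omega(t)\|_{H^1}\le C(\omega_0)(1+|t|)^5 .$$
*If $\omega_0$ is smooth, so is the solution.*

Let $\mathcal O$ be the set of odd $\omega_0\in H^2(\mathbb T)$ with $\omega_0<0$ on $(0,\pi)$ and $\omega_0'(0)<0<\omega_0'(\pi)$.

**Theorem 2.** *(i) Let $\omega_0\in\mathcal O$ and $a=-\omega_0'(0)$. For every $s<3/2$ there are $C,\mu>0$ such that*
$$\|\omega(t)+a\sin x\|_{H^s}\le Ce^{-\mu t}\qquad(t\ge0).$$

*(ii) There is a set $\mathcal U\supset\mathcal O$, open in the mean-zero subspace of $H^2(\mathbb T)$, such that every solution starting in $\mathcal U$ converges to a nonzero ground state, exponentially in $H^s$ for every $s<3/2$.*

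Theorem 1 fails on the real line, where smooth data with one positive and one negative region can blow up [CHH]. It also fails on the circle in $C^\alpha\cap H^s$ for $\alpha<1$, $s<3/2$ [C]. The range of $s$ in Theorem 2 is optimal [JSS].

We do not prove the conjectures in full. Regularity with four or more sign changes remains open, as does relaxation for all nonsymmetric data with two zeros.

**Method.** The energy $\int\omega_x^2/|\omega|$ of [LLR] is not conserved when $\omega$ changes sign: it is created at the zero $c$ where $\omega$ passes from negative to positive. We show that the creation rate is at most $3/4$ of the growth rate of the moment $\int|\omega|/(x-c)^2$, up to terms controlled by a moment at the other zero. By Hardy's inequality, the energy dominates that moment with constant $1$. The gap between $3/4$ and $1$ gives a coercive functional.

Theorem 2 rests on a second functional, of energy–Casimir type, which is an exact Lyapunov functional on all of $\mathcal O$.

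Singular moments and the positivity of their quadratic forms were used for odd data in [C, HQS]. The Mellin transform was applied to such forms in [CCF]. The invariant measure $dx/|\omega|$ appears in [JSS, HQS].

## 2. Preliminaries

We use the standard local theory ([OSW]; see [HQS, §3] for arbitrary mean). For $\omega_0\in H^s$, $s\ge1$, there is a unique maximal solution in $C([0,T);H^s)$. Its mean is constant, and $T<\infty$ forces $\|\omega(t)\|_{H^1}$ to be unbounded. Mean-zero solutions depend continuously on the data in $H^2$ ([EKW], [P, §3]). Changing the normalization of $u$ only translates the solution.

For $H^2$ solutions, $\omega\in C^{1,1/2}$ and $u\in C^{2}$. If $X(\alpha,t)$ is the flow of $u$, then

$$\omega(X,t)=X_\alpha\,\omega_0(\alpha),\qquad \partial_t\log X_\alpha=u_x(X,t). \tag{2.1}$$

So signs and zeros are transported, and slopes at zeros are conserved. The measure $dx/|\omega|$ is invariant, while the measure $\omega\,dx$ grows along the flow at rate $2u_x$.

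Set $\omega_x^2/|\omega|=0$ where $\omega=0$. Let $I(t)$ be a transported interval on which $\pm\omega\ge0$. Then

$$\frac d{dt}\int_{I(t)}\frac{\omega_x^2}{|\omega|}=\pm2\int_{I(t)}\omega_xu_{xx}, \tag{2.2}$$

provided the integral on the left is initially finite. Indeed, that integral equals $\int(\omega_0'+\omega_0\partial_\alpha\log X_\alpha)^2|\omega_0|^{-1}d\alpha$, and $\partial_t\partial_\alpha\log X_\alpha=u_{xx}(X)X_\alpha$.

If $0\le f\in H^2$ is periodic or compactly supported, then (see [LV])

$$\|f'^2/f\|_{L^2}\le3\|f''\|_{L^2}. \tag{2.3}$$

This follows from $\int f'^4/(f+\delta)^2=3\int f'^2f''/(f+\delta)$ as $\delta\downarrow0$.

For data of one sign, $\int|\omega|$ and $\int\omega_x^2/|\omega|$ are therefore finite and conserved. The $H^1$ norm stays bounded, as in [LLR].

The equation is invariant under $\omega\mapsto-\omega(x,-t)$ and $\omega\mapsto-\omega(-x,t)$. To prove Theorem 1 we may thus assume (1.2), $t\ge0$, and
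$$m:=\int_{\mathbb T}\omega\ge0 .$$

We regard $\omega$ as a periodic function on $\mathbb R$ and cut it at its zeros. For a bounded Lipschitz function $g$ on $\mathbb R$ with $g(0)=0$, put

$$U[g](x)=\frac1\pi\int_{\mathbb R}\Big(\log\Big|1-\frac xy\Big|+\frac xy\Big)g(y)\,dy,\qquad V[g](x)=\frac{U[g](x)}x .$$

Then $U(0)=U'(0)=0$ and $U'=xH_{\mathbb R}(g/x)$. Moreover

$$V'(x)=\int_0^1sU''(sx)\,ds,\qquad U''(x)=-\frac1\pi\int\frac{g(y)\,dy}{(x-y)^2}\quad\text{for }x\notin\operatorname{supp}g. \tag{2.4}$$

If $g$ has compact support, then $U''=H_{\mathbb R}g'$. If $\omega$ is periodic and $\omega(0)=0$, the partial fraction expansion of the cotangent gives $u(x)=u(0)+u_x(0)x+U[\omega](x)$.

In §§3–4, the constants $C$ and $c_1$ are positive and absolute.

## 3. An inequality at one zero

**Lemma 3.** *Let $g$ be Lipschitz and supported in $[-L,L]$, with $g(0)=0$. For $x>0$ put $h_\pm(x)=g(\pm x)/(\pm x)$, and define*
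$$\mathcal B(g)=2\int_{\mathbb R}\frac{g}{|x|}V[g]'\,dx,\qquad \mathcal J(g)=-\frac4\pi\int_0^\infty\!\!\int_0^\infty\frac{g(x)g(-y)}{(x+y)^3}\,dx\,dy .$$
*Then*
$$\mathcal B(g)\ge\frac83\mathcal J(g)+\frac{c_1}L\sum_\pm\Big(\int_0^Lh_\pm\Big)^2 .$$

*Proof.* For $x>0$ let
$$k_\pm(x)=\frac1\pi\,\mathrm{p.v.}\!\int_0^\infty\frac{h_\pm(y)}{x-y}dy+\frac1\pi\int_0^\infty\frac{h_\mp(y)}{x+y}dy .$$
Since $U'=xH_{\mathbb R}(g/x)$, we have $\pm V'(\pm x)=k_\pm(x)-\int_0^1s\,k_\pm(sx)\,ds$.

Use the unitary Mellin transform $\hat h(\tau)=(2\pi)^{-1/2}\int_0^\infty h\,x^{-1/2-i\tau}dx$. Testing on $x^{-1/2+i\tau}$ gives these multipliers:

| Operator | Multiplier |
|---|---|
| kernel $\frac1{\pi(x-y)}$ | $-i\tanh\pi\tau$ |
| kernel $\frac1{\pi(x+y)}$ | $\operatorname{sech}\pi\tau$ |
| kernel $\frac{4xy}{\pi(x+y)^3}$ | $2(\frac14+\tau^2)\operatorname{sech}\pi\tau$ |
| $k\mapsto k-\int_0^1s\,k(s\,\cdot)\,ds$ | $(\frac34+\tau^2+i\tau)/(\frac94+\tau^2)$ |

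We have the identity
$$\tfrac34+\tau^2-\tfrac43(\tfrac14+\tau^2)(\tfrac94+\tau^2)=-\tfrac73\tau^2-\tfrac43\tau^4 .$$
Plancherel's theorem therefore gives

$$\mathcal B-\frac83\mathcal J=2\int_{\mathbb R}\frac{\tau\sinh(\pi\tau)\big(|\hat h_+|^2+|\hat h_-|^2\big)-\big(\frac73\tau^2+\frac43\tau^4\big)\,2\operatorname{Re}\big(\hat h_+\overline{\hat h_-}\big)}{(\frac94+\tau^2)\cosh\pi\tau}\,d\tau .$$

Now $\frac34\tau\sinh\pi\tau\ge\frac{3\pi}4\tau^2+\frac{\pi^3}8\tau^4\ge\frac73\tau^2+\frac43\tau^4$. Hence
$$\mathcal B-\frac83\mathcal J\ge\frac12\sum_\pm\int w\,|\hat h_\pm|^2,\qquad w(\tau)=\frac{\tau\tanh\pi\tau}{\frac94+\tau^2}.$$

By scaling, take $L=1$. Choose $\chi\in C_c^\infty([0,\infty))$ with $\chi=1$ on $[0,1]$ and $\int\chi x^{-1/2}dx=0$. Then $\hat\chi$ is a Schwartz function vanishing at $0$, so $\int|\hat\chi|^2/w<\infty$. Thus
$$\Big(\int h_\pm\Big)^2=\Big(\int h_\pm\chi\Big)^2\le C\int w|\hat h_\pm|^2. \qquad\square$$

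## 4. The monotonicity inequality

Let $e(t)=X(e_0,t)$ and $c(t)=X(c_0,t)$. At each time we place the origin at $c(t)$. The negative arc is then $(-L,0)$ and the positive arc is $(0,\ell)$, where $L+\ell=2\pi$. Put
$$\lambda=L/100,\qquad \phi(x)=(1-x/\lambda)_+\quad(x\ge0).$$
Consider

$$E=\int_{\mathbb T}\frac{\omega_x^2}{|\omega|},\qquad M=\int_{-L}^0\frac{|\omega|}{x^2}+\int_0^\lambda\frac{\phi^2\omega}{x^2},\qquad N=\int_{-L}^0\frac{|\omega|}{(x+L)^2}.$$

These integrals diverge logarithmically at simple zeros. Define $E_\varepsilon,M_\varepsilon,N_\varepsilon$ by deleting from the domains the image under the flow of the $\varepsilon$-neighborhood of $\{e_0,c_0\}+2\pi\mathbb Z$. These quantities are finite, by (2.3) with a cutoff.

Differentiate them using (2.1), (2.2), and $\dot\lambda/\lambda=\dot L/L=u_x(0)+V[\omega](-L)$. The resulting integrands are bounded on compact time intervals. Since $\int_{\mathbb T}\omega_xH\omega_x=0$, the derivatives converge boundedly as $\varepsilon\to0$ to

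$$\begin{aligned}
\dot E&:=-4\int_{-L}^0\omega_xu_{xx}\,dx,\\
\dot N&:=2\int_0^L\frac{|\omega(r-L)|}r\int_0^1s\,u_{xx}(sr-L)\,ds\,dr,\\
\dot M&:=-2\int_{-L}^0\frac{|\omega|}{|x|}V[\omega]'\,dx+2\int_0^\lambda\frac{\phi\omega}x\,\mathcal T[\omega]\,dx,
\end{aligned}$$

where
$$\mathcal T[g](x)=\phi(x)V[g]'(x)+\frac{V[g](-L)-V[g](x)}\lambda .$$

**Proposition 4.** *There are absolute constants $K,C>0$ such that*
$$\dot E-\tfrac78\dot M+K\dot N\le-\|\omega\|_{L^1(\mathbb T)}^2+Cm^2 .$$

The constants do not depend on $L$ or $\ell$, so the inequality remains valid as either arc shrinks.

*Proof.* Let $\omega_1,\dots,\omega_4$ be the restrictions of $\omega$ to $(-\infty,-L)$, $(-L,0)$, $(0,2\pi)$ and $(2\pi,\infty)$, extended by zero. Put
$$\tilde\omega=\omega_2+\phi\omega_3,\qquad A=\int_{-L}^0\frac{|\omega|}{x+L}=\int_\ell^{2\pi}\frac{|\omega|}{x-\ell},\qquad B=\int_{\mathbb R}\frac{|\tilde\omega|}{|x|}.$$
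Then
$$\int_{-L}^0|\omega|\le LA,\qquad \|\omega\|_{L^1}\le m+2LA,\qquad \int_\ell^{2\pi}\frac{|\omega|}x\le A. \tag{4.1}$$
The last bound controls the negative part of $\phi\omega/x$ on $(0,\lambda)$, which is present only if $\ell<\lambda$.

**Step 1: the exterior field has a sign.** Moving away from the negative arc in either direction, one meets the positive arc first. Since $m\ge0$, the functions
$$W_0(y)=\int_0^y\omega,\qquad W_1(y)=\int_{-L-y}^{-L}\omega$$
are nonnegative for $y\ge0$. By (2.4) and integration by parts,

$$\begin{aligned}
\gamma_0(z)&:=-U[\omega_3+\omega_4]''(z)=\frac2\pi\int_0^\infty\frac{W_0(y)}{(y-z)^3}dy&&(z<0),\\
\gamma_1(z)&:=-U[\omega_1]''(z)=\frac2\pi\int_0^\infty\frac{W_1(y)}{(y+z+L)^3}dy&&(z>-L).
\end{aligned}$$

Both functions are nonnegative, $\gamma_0$ is nondecreasing, and $\gamma_1$ is nonincreasing. They grow at most logarithmically at the ends of the negative arc. On that arc,
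$$u_{xx}=H_{\mathbb R}\omega_2'-\gamma_0-\gamma_1 .$$
Set $\kappa_0=\gamma_0(-L)$ and $\kappa_1=\int_0^1s\,\gamma_1(sL-L)\,ds$.

**Step 2: the moment $N$.** The contribution of $H_{\mathbb R}\omega_2'$ to $\dot N$ is $-\mathcal B(g)$, where $g=\omega_2(\cdot-L)$. Here $\mathcal J(g)=0$. Lemma 3 and the monotonicity of $\gamma_0,\gamma_1$ give
$$\dot N\le-c_1A^2/L-(\kappa_0+2\kappa_1)A. \tag{4.2}$$

**Step 3: the energy.** The term $H_{\mathbb R}\omega_2'$ contributes nothing to $\dot E$, by skew-symmetry. Hence
$$\dot E=4\int_{-L}^0|\omega|(\gamma_0'+\gamma_1')\le\frac8\pi\int_{-L}^0|\omega(z)|\int_0^\infty\frac{\omega(y)}{(y-z)^3}\,dy\,dz .$$
Subtracting $\frac73\mathcal J(\tilde\omega)$ multiplies the inner integrand by $1-\frac76\phi(y)$. This factor is nondecreasing, at most $1$, and negative for $y<\lambda/7$. Integrating by parts with $W_0\ge0$, we find
$$\int_0^\infty\frac{(1-\frac76\phi(y))\,\omega(y)}{(y-z)^3}dy\le3\int_{\lambda/7}^\infty\frac{W_0(y)}{y^4}dy\le\frac{C\kappa_0}L .$$
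By (4.1),
$$\dot E\le\tfrac73\mathcal J(\tilde\omega)+C\kappa_0A. \tag{4.3}$$

**Step 4: the moment $M$.** Let $\tilde\omega_1=\tilde\omega_4=0$, $\tilde\omega_2=\omega_2$ and $\tilde\omega_3=\phi\omega_3$. Then $\dot M=\mathcal B(\tilde\omega)+\sum_{j=1}^4R_j$, where
$$R_j=-2\int_{-L}^0\frac{|\omega|}{|x|}V[\omega_j-\tilde\omega_j]'+2\int_0^\lambda\frac{\phi\omega}x\big(\mathcal T[\omega_j]-V[\tilde\omega_j]'\big).$$

*The term $R_1$.* We have $V[\omega_1]'\le0$ on $(-L,\infty)$, so the first term is nonnegative. Also $V[\omega_1](-L)=L\kappa_1$, and $-\kappa_1\le V[\omega_1]'\le0$ for $x>0$. Thus $99\kappa_1\le\mathcal T[\omega_1]\le101\kappa_1$ on $(0,\lambda)$. By (4.1), $R_1\ge-C\kappa_1A$.

*The term $R_2$.* The first term vanishes. In the second,
$$\mathcal T[\omega_2]-V[\omega_2]'=\frac{V[\omega_2](-L)-U[\omega_2]'(x)}\lambda=\frac1{\pi\lambda}\int_0^L|\omega(-y)|\Big[\frac1{x+y}+\frac1L\log\frac{L-y}y\Big]dy .$$
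The bracket lies between $-1/(L-y)$ and $2/y$. The whole expression therefore lies between $-CA/L$ and $CB/L$. Use the lower bound where $\omega(x)\ge0$ and the upper bound where $\omega(x)<0$. This gives $R_2\ge-CAB/L$.

*The term $R_4$.* On $(-L,\lambda)$ we have $|U[\omega_4]''|\le C\|\omega\|_{L^1}$. Hence $R_4\ge-C\|\omega\|_{L^1}B$.

*The term $R_3$.* Since $0\le1-\phi(y)\le y/\lambda$, (2.4) and (4.1) give $U[(1-\phi)\omega_3]''\le A/(\pi\lambda)$ on $(-L,0)$. So the first term is at least $-CAB/L$.

For the second term, write $r=x/y$. Differentiating the definition of $V$ gives
$$V[g]'(x)=-\frac1\pi\,\mathrm{p.v.}\!\int\frac{b(r)\,g(y)}{y(y-x)}dy,\qquad b(r)=\frac1r+\frac{(1-r)\log|1-r|}{r^2}.$$
For $0<x<\lambda$ write $\phi(x)-\phi(y)=\vartheta\,(y-x)/\lambda$. Then $\vartheta=1$ for $y\le\lambda$, and $0\le\vartheta\le\lambda/y$ for $y>\lambda$. We obtain
$$\mathcal T[\omega_3]-V[\phi\omega_3]'=\frac1{\pi\lambda}\int_0^{2\pi}\frac{\omega(y)}y\,\varrho(x,y)\,dy,$$
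where
$$\varrho=-\frac{\log|1-r|}r-\vartheta\,b(r)-\beta(y),\qquad \beta(y)=\frac yL\log\Big(1+\frac Ly\Big)=\int_0^1\frac{y\,ds}{y+sL}.$$
Both $\beta(y)$ and $y(1-\beta(y))$ are increasing, and $\beta(\lambda)=\frac{\log101}{100}<\frac1{20}$.

For $r<1$, expansion gives $\varrho=\sum_{n\ge0}\frac{r^n}{n+1}\big(1-\frac\vartheta{n+2}\big)-\beta$. Therefore
$$1-\frac\vartheta2+\frac r3-\beta\le\varrho\le\frac1{1-r}. \tag{4.4}$$
For $r>1$ we have $\vartheta=1$ and $\varrho=-\big(r+\log(r-1)\big)/r^2-\beta$. Using $\log s\le s-1$ for $s=r-1$ and $s=1/(r-1)$, we get
$$-\frac{2(r-1)}{r^2}-\beta\le\varrho\le\frac1{r-1}. \tag{4.5}$$

After symmetrization, the second term of $R_3$ is
$$\frac2{\pi\lambda}\iint_{0<x<y<2\pi}\frac{\omega(x)\omega(y)}{xy}\,S\,dx\,dy,\qquad S=\phi(x)\varrho(x,y)+\phi(y)\varrho(y,x),$$
where a summand is zero if its factor $\phi$ vanishes. We claim that
$$0\le S\le\frac{2\phi(x)\,y}{y-x}. \tag{4.6}$$

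The upper bound follows from (4.4), (4.5) and $\phi(y)\le\phi(x)$. For the lower bound we may assume $x<\lambda$, and there are two cases.

* If $y>\lambda$, then $\phi(y)=0$ and
$$\varrho(x,y)\ge1-\beta(y)-\frac\lambda{2y}\ge\Big(\frac{19}{20}-\frac12\Big)\frac\lambda y>0 .$$
* If $y\le\lambda$, then $\varrho(x,y)\ge\frac9{20}+\frac r3$ and $\varrho(y,x)\ge-2r(1-r)-\frac1{20}$. Hence $S\ge\phi(y)\big(\frac25-\frac53r+2r^2\big)$. This is nonnegative because $\frac{25}9<\frac{16}5$.

By (4.6), only pairs with $x<\ell<y$ contribute negatively. Their contribution is at least
$$-\frac4{\pi\lambda}\int_0^\ell\frac{\phi\omega}x\,dx\int_\ell^{2\pi}\frac{|\omega|}{y-\ell}\,dy\ge-\frac{CAB}L .$$
Thus $R_3\ge-CAB/L$.

**Step 5: conclusion.** Apply Lemma 3 to $\tilde\omega$. By (4.1), $B\le|\int h_+|+|\int h_-|+2A$. Therefore
$$\dot M\ge\frac83\mathcal J(\tilde\omega)+\frac{c_1B^2}{3L}-C\Big(\frac{A^2+AB}L+\kappa_1A+\|\omega\|_{L^1}B\Big).$$
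Since $L<2\pi$, (4.1) gives $\|\omega\|_{L^1}^2\le C(m^2+A^2/L)$. Young's inequality now yields
$$\dot M\ge\tfrac83\mathcal J(\tilde\omega)-C\big(A^2/L+\kappa_1A+m^2\big).$$
Because $\frac78\cdot\frac83=\frac73$, combining this with (4.3) gives
$$\dot E-\tfrac78\dot M+\|\omega\|_{L^1}^2\le C\big(A^2/L+(\kappa_0+\kappa_1)A+m^2\big).$$
Add a sufficiently large multiple of (4.2). $\square$

## 5. Proof of Theorem 1

Constants may now depend on $\omega_0$, but not on $t$. Put $\Gamma(t)=\int_0^t\|u_x\|_{L^\infty}$.

**The Hardy deficit.** Let $I=(z_1,z_2)$ be either of the two arcs. Define
$$\sigma=\frac{(x-z_1)(z_2-x)}{|I|},\qquad h=\frac{|\omega|}\sigma,\qquad \mathcal E_I=\int_I\Big(\frac{\sigma h_x^2}h+\frac{2h}{|I|}\Big)dx,$$
and let $\mathcal E$ be the sum over both arcs. From $\sigma_{xx}=-2/|I|$ and $\sigma_x^2=1-4\sigma/|I|$ we get
$$\frac{\omega_x^2}{|\omega|}=\frac{\sigma h_x^2}h+\frac{2h}{|I|}+\sum_{z\in\partial I}\frac{|\omega|}{(x-z)^2}+2(\sigma_xh)_x. \tag{5.1}$$

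The quantity $\mathcal E$ is finite for $\omega\in H^2$. To see this, write $\sigma h_x^2/h=(|\omega|_x-\sigma_xh)^2/|\omega|$. Near an endpoint with nonzero slope this is bounded, since $\omega\in C^{1,1/2}$. Elsewhere $|\omega|\mathbf 1_I$ is locally $H^2$, so (2.3) applies, and $h^2/|\omega|=O(\sigma^{-1/2})$.

Next we show that
$$\|\omega\|_{H^1}\le C\mathcal E. \tag{5.2}$$
Let $\xi=\log\frac{x-z_1}{z_2-x}$. Then $dx=\sigma\,d\xi$, $\sigma=|I|/(4\cosh^2\frac\xi2)$, and
$$\mathcal E_I=\int_{\mathbb R}\Big(4(\partial_\xi\sqrt h)^2+\frac h{2\cosh^2(\xi/2)}\Big)d\xi .$$
By Cauchy–Schwarz, $h\le C\mathcal E_I(1+|\xi|)$. Since $|\omega|_x=h_\xi+\sigma_xh$,
$$\int_I\omega_x^2\,dx\le2\sup(\sigma h)\int\frac{h_\xi^2}h\,d\xi+2\int\sigma h^2\,d\xi\le C\mathcal E_I^2 .$$
As $\omega$ has a zero, (5.2) follows.

**The divergent moments.** For an endpoint $z$ of $I$, let $P^\varepsilon_{I,z}(t)$ be the integral of $|\omega|/(x-z)^2$ over the arc truncated as in §4. We claim that for all small $\varepsilon$,
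$$P^\varepsilon_{I,z}(t)-P^\varepsilon_{I,z}(0)\ge-C(1+\Gamma(t)). \tag{5.3}$$

Label particles by their initial distance $\alpha$ from the endpoint. Let $f_0(\alpha)$ be the initial value of $|\omega|$, and let $a=f_0'(0)$. Then $f_0=a\alpha+O(\alpha^{3/2})$. If $a=0$, then $P^\varepsilon_{I,z}(0)$ is bounded and (5.3) is immediate.

If $a>0$, fix a small $\delta$ with $f_0>0$ on $(0,\delta]$. The distance $r_\alpha$ at time $t$ satisfies $|\log(r_\alpha/\alpha)|\le\Gamma$. Use $|\omega|/r^2\ge2a/r-a^2/|\omega|$ and the invariance of $dx/|\omega|$ to get
$$P^\varepsilon_{I,z}(t)\ge2a\log\frac{r_\delta}{r_\varepsilon}-a^2\int_\varepsilon^\delta\frac{d\alpha}{f_0}\ge\int_\varepsilon^\delta\Big(\frac{f_0}{\alpha^2}-\frac{(f_0-a\alpha)^2}{\alpha^2f_0}\Big)d\alpha-4a\Gamma .$$
The subtracted fraction is bounded. This proves (5.3).

**The a priori bound.** Integrate (5.1) over the truncated arcs. At the endpoints $\sigma_xh\to\pm|\omega_x|$, so the boundary terms tend to a constant independent of time. Also $N_\varepsilon$ is one of the four moments $P^\varepsilon_{I,z}$, and
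$$M_\varepsilon=\sum_IP^\varepsilon_{I,c}-Z+o(1),\qquad Z=\int_0^\ell\frac{(1-\phi^2)\omega}{x^2}+\int_\ell^{2\pi}\frac{\phi^2|\omega|}{x^2}\in[0,\infty).$$
Consequently, at each fixed time,
$$E_\varepsilon-\tfrac78M_\varepsilon+KN_\varepsilon=\mathcal E+\tfrac78Z+\sum_{I,z}w_{I,z}P^\varepsilon_{I,z}+\text{const}+o(1),$$
with positive weights $w_{I,z}\in\{\frac18,1,1+K\}$.

Subtract the value at time $0$ and let $\varepsilon\to0$. Proposition 4, (5.2) and (5.3) give
$$\|\omega(t)\|_{H^1}+\int_0^t\|\omega\|_{L^1}^2\le CY(t),\qquad Y=1+t+\Gamma .$$

Splitting the Fourier series into low and high frequencies gives $\|H\omega\|_{L^\infty}\le C\|\omega\|_{L^1}^{1/3}\|\omega\|_{H^1}^{2/3}$. Since $Y$ is increasing, Hölder's inequality yields
$$\Gamma\le CY^{2/3}\int_0^t\|\omega\|_{L^1}^{1/3}\le CY^{5/6}t^{5/6}.$$
Hence $Y\le C(1+t)^5$ throughout the lifespan. The continuation criterion completes the proof of Theorem 1. $\square$

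## 6. A Lyapunov functional for odd solutions

Let $\omega_0\in\mathcal O$. Rescaling amplitude and time, assume $\omega_0'(0)=-1$. Write
$$f=-\omega=\sin x+\eta,\qquad u=\sin x+v .$$
By (2.1), $\eta_x(0,t)=0$, and $f$ is comparable to $\sin x$ on $(0,\pi)$, locally uniformly in time. All integrals in this section are over $(0,\pi)$. Put

$$p=1-\cos x,\qquad q=1-\cos y,\qquad D=1-\cos x\cos y=p+q-pq,\qquad \rho=\frac{\sin x\sin y}D .$$

For odd functions the Biot–Savart law reads $u=\int Gf\,dy$ and $v=\int G\eta\,dy$, where
$$G(x,y)=\frac2\pi\sum_{k\ge1}\frac{\sin kx\sin ky}k=\frac1\pi\operatorname{artanh}\rho\ \ge\ \frac{\sin x\sin y}{2\pi}. \tag{6.1}$$
Define
$$\psi=\frac{\sin x}{p^2},\qquad \nu=-\psi'-2\psi\cot x=\frac{1+p}{p^2},\qquad \mathcal F=\int\psi\,\frac{\eta^2}f\,dx .$$
By Hardy's inequality $\eta/p\in L^2$, so $\mathcal F$ is finite.

**Proposition 5.** $\displaystyle\ \frac{d\mathcal F}{dt}\le-\frac1{20}\int\nu\,\frac uf\,\eta^2\,dx .$

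*Proof.* The measure $dx/f$ is invariant, and
$$(\partial_t+u\partial_x)\eta=u_xf-u\cos x=f\,(v_x-v\cot x)+u\eta\cot x .$$
Therefore
$$\frac{d\mathcal F}{dt}=-\int\nu\frac uf\eta^2+\mathcal Q(\eta),\qquad \mathcal Q(\eta)=2\int\psi\eta\,(v_x-v\cot x). \tag{6.2}$$
To justify this, integrate in time over transported compact subintervals and exhaust $(0,\pi)$. Dominated convergence applies, since $\eta/p\in L^2$ and $|v_x\sin x-v\cos x|\le Cp\|v\|_{C^2}$.

Insert $u=\int Gf\,dy$, symmetrize, and use the arithmetic–geometric mean inequality. The unknown $f$ drops out:
$$\int\nu\frac uf\eta^2\ge\iint G\sqrt{(1+p)(1+q)}\;|\zeta(x)\zeta(y)|,\qquad \zeta=\frac\eta p. \tag{6.3}$$

It remains to bound $\mathcal Q$ by $\frac{19}{20}$ times the right side. Both expressions are continuous on the space of odd $H^2$ functions with $\eta'(0)=0$, so we may take $\eta$ smooth. Using $G_x=\frac{\sin y}{\pi(q-p)}$ and symmetrizing,
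$$\mathcal Q=\iint\Big[\frac{\sin x\sin y}\pi\,\frac{p+q}{p^2q^2}-\Big(\frac{1-p}{p^2}+\frac{1-q}{q^2}\Big)G\Big]\eta(x)\eta(y).$$
Note that
$$q^2(1-p)+p^2(1-q)=(p+q)D-2pq,\qquad \rho^2=\frac{pq(2-p)(2-q)}{D^2}.$$
Write $G=\rho/\pi+\rho^2G_1$, where $G_1=\frac1\pi\sum_{j\ge0}\frac{\rho^{2j+1}}{2j+3}$. Then
$$\mathcal Q=\iint\Big[2G-(2-p)(2-q)\Big(1+\frac{pq}D\Big)G_1\Big]\zeta(x)\zeta(y).$$
Each term is bounded by $CG$, so the integrals converge absolutely.

The kernel $1/D=\sum_{j\ge0}\cos^jx\cos^jy$ is positive semidefinite. By the Schur product theorem, so are all powers of $\rho$, and hence $G$, $G_1$ and $pqG_1/D$. The kernel $G_1-\frac13G$ is also positive semidefinite, because $\frac1{2j+3}\ge\frac1{3(2j+1)}$.

Discard $pqG_1/D$, replace $G_1$ by $\frac13G$, and add the positive semidefinite kernel $\frac1{64}(5p-4)(5q-4)G$. This gives
$$\mathcal Q\le\iint G\,R(p,q)\,\zeta(x)\zeta(y),\qquad R=2-\frac{(2-p)(2-q)}3+\frac{(5p-4)(5q-4)}{64}.$$

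The corner values are $R(0,0)=\frac{11}{12}$, $R(0,2)=R(2,0)=\frac{13}8$ and $R(2,2)=\frac{41}{16}$. So the inequalities
$$0\le R\le\tfrac{19}{20}\sqrt{(1+p)(1+q)}$$
hold at the corners of $[0,2]^2$. They extend to the whole square, since $R$ is affine and the right side is concave in each variable separately. Together with (6.2) and (6.3), this proves the proposition. $\square$

## 7. Proof of Theorem 2

We need one estimate to reach the optimal Sobolev range.

**Lemma 6.** *Let $\omega$ be a global mean-zero $H^2$ solution. Suppose that $\|\omega(t)\|_{H^1}$ is polynomially bounded and that $\sum_{|k|\ge2}|\hat\omega_k(t)|$ decays exponentially. Then $\|\omega(t)\|_{H^{3/2}}$ is polynomially bounded.*

*Proof.* From (1.1),
$$\frac d{dt}\sum_k|k|^3|\hat\omega_k|^2=2i\sum_{k_1+k_2+k_3=0}|k_3|^3\,\frac{k_2-k_1}{|k_1|}\,\hat\omega_{k_1}\hat\omega_{k_2}\hat\omega_{k_3}.$$
The sum runs over nonzero frequencies and converges absolutely for $\omega\in H^2$. For $1\le j\le l$, the symbol summed over the six permutations of $\pm(j,l,-j-l)$ equals
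$$\mp\frac{jl(j^2+4jl+l^2)}{j+l}.$$
This is $O(l^2)$ for $j=1$ and $O(l^3)$ in general. Hence
$$\frac d{dt}\|\omega\|_{\dot H^{3/2}}^2\le C|\hat\omega_1|\,\|\omega\|_{H^1}^2+C\Big(\sum_{j\ge2}|\hat\omega_j|\Big)\|\omega\|_{\dot H^{3/2}}^2 .$$
Grönwall's inequality concludes. $\square$

**Proof of (i).** Keep the notation of §6, and let $\Sigma=\int_0^\pi f\sin x\,dx$. Since $\psi\ge\frac14\sin x$, Cauchy–Schwarz gives
$$\Big|\Sigma-\frac\pi2\Big|\le\int_0^\pi|\eta|\sin x\,dx\le2\sqrt{\mathcal F\,\Sigma}. \tag{7.1}$$
As $\mathcal F$ is nonincreasing, $\Sigma$ stays between two positive constants.

By (6.1), $u\ge\Sigma\sin x/(2\pi)$. Also $\nu\sin x\ge\psi$. Proposition 5 therefore gives
$$\frac{d\mathcal F}{dt}\le-\frac{\Sigma}{40\pi}\,\mathcal F,$$
so $\mathcal F$ decays exponentially.

By (7.1) and $|\sin kx|\le|k|\sin x$, we get $|\hat\eta_k|\le C|k|e^{-\mu t}$ for some $\mu>0$. Thus $\eta$ decays exponentially in $H^{-2}$. Interpolation with Theorem 1 gives exponential decay in $H^s$ for $s<1$, and hence of $\sum_k|\hat\eta_k|$. Lemma 6 and a second interpolation give exponential decay in $H^s$ for all $s<3/2$. $\square$

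**Proof of (ii).** Put $\|\eta\|_*=\|\eta_x/\sin(x/2)\|_{L^2(-\pi,\pi)}$. We use the local stability theorem of [LLR] in the following form.

> There is $\delta_0>0$ with this property. If $\omega_0\in H^1$ has mean zero, $\omega_0(0)=0$ and $\|\omega_0+\sin x\|_*<\delta_0$, then the solution normalized by $u(0,t)=0$ is global and satisfies $\|\omega(t)+\sin x\|_*\le Ce^{-t/4}$.

We first show that the odd solution of part (i) enters this ball. It satisfies
$$\eta_{xt}+u\eta_{xx}=fv_{xx}+(v-\eta)\sin x .$$
Multiply by $w\eta_x$ with $w=\sin^{-2}(x/2)$, and integrate. The boundary term at $0$ vanishes because $\eta_x=o(|x|^{1/2})$. We have
$$(w\sin x)_x=-w,\qquad |(wv)_x|\le Cw\|\eta\|_{H^1},\qquad \sqrt w\,|f|\le C(1+\|\eta\|_*).$$
Therefore
$$\frac d{dt}\|\eta\|_*^2\le-\|\eta\|_*^2+C\|\eta\|_{H^1}\big(\|\eta\|_*+\|\eta\|_*^2\big).$$
By (i), $\|\eta\|_{H^1}\to0$, and so $\|\eta\|_*\to0$. Fix $t_1$ with $\|\eta(t_1)\|_*<\delta_0$.

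Now let $\omega^\sharp$ be a solution whose datum has mean zero and is sufficiently close to $\omega_0$ in $H^2$. By continuous dependence, $\omega^\sharp(t_1)$ has a simple zero $z$ near $0$, with slope $-a^\sharp$ near $-1$. The difference
$$\omega^\sharp(\cdot+z,t_1)/a^\sharp-\omega(\cdot,t_1)$$
is small in $H^2$ and vanishes at $0$ together with its derivative. By Hardy's inequality it is small in $\|\cdot\|_*$.

The quoted theorem now applies. It shows that $\omega^\sharp(\cdot+z(t),t)\to-a^\sharp\sin x$ exponentially in $H^1$, where $z(t)$ is the transported zero. Then $\dot z=u^\sharp(z,t)$ decays exponentially, so $z(t)$ converges exponentially to a limit $z_\infty$.

Thus $\omega^\sharp(t)\to-a^\sharp\sin(x-z_\infty)$ exponentially in $H^1$. Lemma 6 and interpolation extend this to every $s<3/2$. Take $\mathcal U$ to be the union of these neighborhoods over $\omega_0\in\mathcal O$. $\square$

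## References

[C] J. Chen, *On the regularity of the De Gregorio model for the 3D Euler equations*, J. Eur. Math. Soc. 27 (2025), 1619–1677.

[CCF] A. Córdoba, D. Córdoba, M. A. Fontelos, *Formation of singularities for a transport equation with nonlocal velocity*, Ann. of Math. 162 (2005).

[CHH] J. Chen, T. Y. Hou, D. Huang, *On the finite time blowup of the De Gregorio model for the 3D Euler equations*, Comm. Pure Appl. Math. 74 (2021).

[DG] S. De Gregorio, *On a one-dimensional model for the three-dimensional vorticity equation*, J. Stat. Phys. 59 (1990).

[EJ] T. M. Elgindi, I.-J. Jeong, *On the effects of advection and vortex stretching*, Arch. Ration. Mech. Anal. 235 (2020).

[EKW] J. Escher, B. Kolev, M. Wunsch, *The geometry of a vorticity model equation*, Commun. Pure Appl. Anal. 11 (2012).

[GJ] J. Guo, Q. Jiu, *Stability and instability on the De Gregorio modification of the Constantin–Lax–Majda model*, arXiv:2506.02800.

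[HQS] T. Y. Hou, X. Qin, P. Song, *The periodic generalized Constantin–Lax–Majda equation II: global regularity and singularity formation*, arXiv:2611.36523.

[JSS] H. Jia, S. Stewart, V. Šverák, *On the De Gregorio modification of the Constantin–Lax–Majda model*, Arch. Ration. Mech. Anal. 231 (2019).

[LLR] Z. Lei, J. Liu, X. Ren, *On the Constantin–Lax–Majda model with convection*, Comm. Math. Phys. 375 (2020).

[LV] P.-L. Lions, C. Villani, *Régularité optimale de racines carrées*, C. R. Acad. Sci. Paris 321 (1995).

[OSW] H. Okamoto, T. Sakajo, M. Wunsch, *On a generalization of the Constantin–Lax–Majda equation*, Nonlinearity 21 (2008), 2447–2461.

[P] M. M. G. Pascual-Caballo, *On the instability of De Gregorio excited states*, arXiv:2610.03287.
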